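\documentclass[10pt]{article}

\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumerate}

\def\x{\times}
\def\del{\partial}
\def\eps{\varepsilon}
\def\bbr{{\mathbb R}}
\def\bbz{{\mathbb Z}}
\def\bbc{{\mathbb C}}
\def\cp{{\mathcal P}}
\def\cm{{\mathcal M}}
\def\ck{{\mathcal K}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\iNt}{int}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{dEf}[thm]{Definition}
\newtheorem{question}{Question}

\title{Unlinked measures and the existence of\\ Birkhoff sections for flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

This paper is about the following

\begin{question}
\label{quest:main}
Let $V$ be a smooth, nowhere vanishing vector field on a closed
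3-manifold $M$. Which condition on the invariant measures of $V$ is
necessary and sufficient for the existence of a Birkhoff section?
\end{question}

A {\em Birkhoff section} is a compact immersed surface whose boundary
covers a link $L$ of periodic orbits, whose interior is embedded in
$M\setminus L$ and transverse to $V$, and which meets every orbit
segment of some fixed length. Following Poincar\'e and Birkhoff
\cite{Bi}, one uses such a surface to reduce the flow to a surface
diffeomorphism.

For sections without boundary the answer is due to Schwartzman
\cite{Sw}. Such a section amounts to a closed 1-form which is positive
on $V$, and it exists exactly when no invariant probability measure is
homologous to zero. Sullivan \cite{Su} extended this duality to cone
structures. Farber, Kappeler, Latschev and Zehnder \cite{FKLZ} and
Latschev \cite{La} extended it to Lyapunov 1-forms, which may have
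{\em zeros} along an invariant set. For a chain recurrent flow on a
homology sphere none of these forms exist. One must then allow the form
to have {\em poles} along periodic orbits, and its level sets become
Birkhoff sections.

If the link $L$ is given, duality still decides whether a section
exists; see Fried \cite{Fr:1}, Ghys \cite{Gh} and Hryniewicz \cite{Hr}.
The difficulty in Question~\ref{quest:main} is that $L$ has to be found.
This has been done for flows with additional structure: for transitive
Anosov flows \cite{Fr:2}, for convex energy surfaces in $\bbr^4$
\cite{HWZ}, for generic Reeb flows \cite{CM,CDHR}, and very recently for
all Reeb flows by Cristofaro-Gardiner and Edtmair \cite{CE}. Cardona and
Rechtman \cite{CR} obtained sections for a $C^1$-dense set of stable
Hamiltonian structures.

Here we answer Question~\ref{quest:main} for all chain recurrent flows
on rational homology spheres. A flow is {\em chain recurrent} if every
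point is chain recurrent in the sense of Conley. This holds for all
volume-preserving flows, and so for all Hamiltonian flows on compact
regular energy surfaces.

On a rational homology sphere, any two finite signed invariant measures
have a linking number $\lk(\mu,\nu)$. This symmetric bilinear form goes
back to Arnold \cite{Ar} and Ghys \cite{Gh}, and we construct it in
\S~\ref{linking}. It takes over the role of the homology class in
Schwartzman's theorem.

\begin{dEf}
An invariant probability measure $\mu$ is called {\em unlinked} if
$\lk(\mu,\nu)=0$ for every invariant probability measure $\nu$.
\end{dEf}

Our main result is the following.

\begin{thm}
\label{thm:main}
Let $V$ be a smooth, nowhere vanishing, chain recurrent vector field on
a rational homology 3-sphere. Then $V$ has a Birkhoff section if and
only if it has no unlinked measure.
\end{thm}

No contact form, genericity or periodic orbit is assumed. Both cases
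occur. For example, the horocycle flow on the Brieskorn sphere
$\Sigma(2,3,7)$ has no periodic orbits, and its only invariant
probability measure is unlinked.

The boundary of the section is supplied by our second theorem, which is
a three-dimensional statement of Poincar\'e--Birkhoff type.

\begin{thm}
\label{thm:periodic}
Let $V$ be as in Theorem~\ref{thm:main}, without unlinked measures, and
let $\nu$ be a finite signed invariant measure. If $\lk(\mu,\nu)>0$ for
some invariant probability measure $\mu$, then $\lk(\gamma,\nu)>0$ for
some periodic orbit $\gamma$.
\end{thm}

Relations of this kind between action and linking numbers were studied
for Reeb flows in \cite{BHS} and applied to Birkhoff sections in
\cite{CDHR}. We note two consequences. Recall that $V$ is {\em
geodesible} if there is a 1-form $\lambda$ with $\lambda(V)>0$ and
$i_Vd\lambda=0$.

\begin{cor}
\label{cor:geodesible}
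Every chain recurrent geodesible vector field on a rational homology
3-sphere has a Birkhoff section.
\end{cor}

This applies to Reeb fields, to the fields of stable Hamiltonian
structures and to nowhere vanishing Beltrami fields. The next statement
says that in the presence of a section, periodic orbits decide whether
an energy surface is of contact type.

\begin{cor}
\label{cor:contact}
Let $V$ be a nowhere vanishing vector field on a rational homology
3-sphere which preserves a volume form $\upsilon$, and write
$i_V\upsilon=d\alpha$. Then $\alpha$ can be chosen with $\alpha(V)>0$ if
and only if $V$ has a Birkhoff section and there is a $c>0$ such that
$\int_\gamma\alpha\geq c\,T_\gamma$ for every periodic orbit $\gamma$,
where $T_\gamma$ is the period.
\end{cor}

To prove Theorem~\ref{thm:periodic}, we build symplectic forms on
$M\x[-1,1]$ out of the invariant measures themselves. The measures are
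smoothed at a fixed scale outside a thin middle layer, and at an
arbitrarily fine scale in the center of that layer. The absence of
unlinked measures is what makes these forms nondegenerate. We then find
holomorphic curves of bounded area whose slices in the center converge
to periodic orbits. A sharp area estimate controls the linking number of
the slices with $\nu$.

The smoothing is described in \S~\ref{smoothing} and carried out in the
appendix. The curves are constructed in \S~\ref{curves}. There we show
that {\em every} symplectic form on $M\x[-1,1]$ extends to a self-dual
harmonic form on a closed 4-manifold with $b^+=1$, so that a theorem of
Taubes \cite{Ta} applies. The extension is a Runge-type argument in the
spirit of Donaldson \cite{Do}. The use of ball packings for sharp area
bounds follows Hutchings \cite{Hu}, and holomorphic curves near
hypersurfaces which are not of contact type were used by Fish and Hofer
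\cite{FH}. The results stated above are proved in \S~\ref{sections}.

Chain recurrence enters only through Lemma~\ref{lem:background}, whereas
$b_1(M)=0$ is used throughout. We do not know how to remove either
assumption. In particular, we recover the theorem of \cite{CE} only on
rational homology spheres.

\section{The linking form}
\label{linking}

Throughout, $M$ is a closed, connected, oriented 3-manifold with
$H_1(M;\bbr)=0$, and $V$ is smooth and nowhere zero. We fix a metric
with $|V|=1$, with volume form $\vol$, and let $\vartheta$ be the 1-form
dual to $V$. We write $\cm$ for the space of finite signed invariant
measures, and $\cp\subset\cm$ for the weakly compact convex set of
probability measures. A periodic orbit $\gamma$ is identified with its
time measure, of mass $T_\gamma$.

Each $\mu\in\cm$ defines a closed 1-current
$[\mu](\beta)=\int\beta(V)\,d\mu$. A 2-form $\omega$ is identified with
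the current $\beta\mapsto\int\beta\wedge\omega$. If $\omega=i_Y\vol$ and
$Y$ lies in a given cone, we say that $\omega$ {\em points into} this
cone.

\begin{lem}
\label{lem:convex}
\begin{enumerate}[(i)]
\item If $k$ is continuous and $a<\int k\,d\mu<b$ for all $\mu\in\cp$,
then $a<k+df(V)<b$ for some smooth function $f$.
\item A linear space of continuous affine functions on $\cp$ without a
common zero contains a strictly positive function.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), approximate $k$ by a smooth function and average it over a long
time. For (ii), choose finitely many of the functions without a common
zero. They map $\cp$ to a compact convex subset of $\bbr^n$ which misses
the origin, and some linear functional is positive on this subset.
\end{proof}

Choose a global orthonormal frame, and for nearby points put
$e(x,y)=\exp_x^{-1}(y)\in\bbr^3$. There is a {\em Gauss form} $G$ on the
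complement of the diagonal in $M\x M$ with the following properties (see
\cite{BC}). Near the diagonal it is, up to sign and up to a smooth form,
the pullback of the normalized area form of $S^2$ under $e/|e|$. For
every closed 1-current $T$ of finite mass, integration in the second
variable gives a 1-form $G_T$ with $dG_T=T$, which is smooth if $T$ is.
We average $G$ with its transpose, so that the function
$g(x,y)=G(V(x),V(y))$ is symmetric.

Let $r$ be the distance from $x$ to $y$. In a flow box with $V=\del_t$,
write $x=(t,w)$ and $y=(t',w')$. Then
\begin{equation}
\label{eq:kernel}
|G|\leq Cr^{-2},\qquad |g(x,y)|\leq C\big(1+|w-w'|\,r^{-2}\big).
\end{equation}
Indeed, the singular part of $g$ comes from $\det(e,D_1e,D_2e)/|e|^3$,
where $D_1=\del_{t'}$ and $D_2=\del_t+\del_{t'}$. Here $D_2e=O(r)$ and
$e\x D_1e=O(|w-w'|+r^2)$.

In a flow box, $\mu\in\cm$ is a product $dt\,d\tau(w)$. Hence
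$$
m_\mu(r):=\sup_x\ r^{-1}|\mu|(B(x,r))
$$
is at most $C\|\mu\|$. We call $\mu$ {\em diffuse} if it gives no mass
to any periodic orbit. In this case $\tau$ has no atoms, so that
$m_\mu(r)\to0$ as $r\to0$. Integrating (\ref{eq:kernel}) first in $t'$
gives
\begin{equation}
\label{eq:near}
\int_{B(x,r)}|g(x,y)|\,d|\mu|(y)\leq C\,m_\mu(r).
\end{equation}
So $g_\mu(x):=\int g(x,y)\,d\mu(y)$ is bounded by $C\|\mu\|$, and it is
continuous if $\mu$ is diffuse.

For a link $L$ of periodic orbits, let $M_L$ be obtained from $M$ by
replacing $L$ with its unit normal bundle. The flow extends smoothly to
$M_L$. Near a periodic orbit $\gamma$ we use positively oriented polar
coordinates $(t,r,\theta)$, where $t$ is the time along $\gamma$. Let
$\lambda_\gamma$ be a smooth closed 1-form on $M_\gamma$ whose periods
are the linking numbers with $\gamma$. Every $\mu\in\cp$ has an
invariant lift $\hat\mu$ to $M_\gamma$. The flow on the boundary torus
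has a single rotation number, so the integral
\begin{equation}
\label{eq:lift}
\int_{M_\gamma}\lambda_\gamma(V)\,d\hat\mu
\end{equation}
does not depend on the lift.

Near $\gamma$ we have $G_{[\gamma]}=d\theta/2\pi+O(|\log r|)$. Thus
$G_{[\gamma]}-\lambda_\gamma$ is the differential of a bounded function
on $M\setminus\gamma$. If $\mu(\gamma)=0$, it follows that
(\ref{eq:lift}) equals $\int g_\gamma\,d\mu$. Approximating boundary
orbits by long interior orbit segments, we also see that (\ref{eq:lift})
is always at most $CT_\gamma$ in absolute value. Therefore there are
uniformly bounded constants $c_\gamma$ such that (\ref{eq:lift}) equals
$\int g_\gamma\,d\mu+c_\gamma T_\gamma\,\mu(\gamma)$ for all $\mu$.

\begin{dEf}
The {\em linking form} on $\cm$ is
$$
\lk(\mu,\nu):=\iint g\,d\mu\,d\nu+\sum_\gamma
c_\gamma\,\mu(\gamma)\,\nu(\gamma).
$$
\end{dEf}

It is symmetric and bilinear, and $|\lk(\mu,\nu)|\leq C\|\mu\|\|\nu\|$.
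By construction $\lk(\mu,\gamma)$ equals (\ref{eq:lift}). In particular
$\lk(\gamma,\gamma')$ is the usual linking number if
$\gamma\neq\gamma'$, and $\lk(\gamma,\gamma)$ is the transverse rotation
number in the Seifert framing.

Fix a smooth nonincreasing function $\psi$ which equals $1$ on $[0,1]$
and $0$ on $[2,\infty)$.

\begin{lem}
\label{lem:angle}
Let $\gamma$ be a periodic orbit and $\eta>0$. One can choose
$\lambda_\gamma$ and a closed 1-form $\varpi$ in the variables
$(t,\theta)$ with $\varpi(\del_\theta)>0$ such that, for all small
$r_0$,
$$
\lambda_\gamma=\varpi+{\rm const}\cdot dt\quad\text{and}\quad
|\varpi(V)|\leq\eta\qquad\text{on }\{r\leq2r_0\}.
$$
The function $k_\gamma:=(\lambda_\gamma-\psi(r/r_0)\varpi)(V)$ is smooth
on $M$, and $|\int k_\gamma\,d\mu-\lk(\mu,\gamma)|\leq\eta$ for all
$\mu\in\cp$.
\end{lem}

\begin{proof}
Choose the constant $c$ so that $d\theta/2\pi-c\,dt$ has mean zero along
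all orbits in the boundary torus, and let $\varpi$ be the average of
this form over a long time. The flow preserves the oriented meridians,
so $\varpi(\del_\theta)>0$. Since $\lambda_\gamma-\varpi$ has period
zero on the meridian, we can make it a multiple of $dt$ near the torus
by adding an exact form to $\lambda_\gamma$. The last assertion follows
from (\ref{eq:lift}).
\end{proof}

Splitting $\nu$ into a diffuse part, finitely many periodic orbits and a
remainder of small mass, we conclude that {\em $\lk(\cdot,\nu)$ is
continuous on $\cp$ for every $\nu\in\cm$} (compare \cite{CI,Gh}). The
next statement is the known duality for a given link
\cite{Fr:1,Gh,Hr}.

\begin{prop}
\label{prop:fried}
$V$ has a Birkhoff section if and only if some finite real combination
$\kappa=\sum n_i\gamma_i$ of periodic orbits satisfies
$\lk(\mu,\kappa)>0$ for all $\mu\in\cp$.
\end{prop}

\begin{proof}
Given $\kappa$, we may assume that the $n_i$ are nonzero integers and
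that $\lambda=\sum n_i\lambda_{\gamma_i}$ has integral periods on $M_L$,
where $L=\bigcup\gamma_i$. After adding an exact form, $\lambda$ is
nowhere zero on the boundary meridians. Its average over a long time
keeps this property, and it is positive on $V$ by (\ref{eq:lift}). It is
the differential of a map $M_L\to\bbr/\bbz$. A fiber of this map is
transverse to $V$ and to the boundary meridians, so it projects to a
Birkhoff section.

Conversely, let $S$ be a Birkhoff section which meets all orbit segments
of length $T$. Coorient it by $V$, let $\kappa$ be its boundary, and
define $\lambda$ as above. The surface $S$ lifts to a compact immersed
surface in $M_L$ which is dual to $\lambda$. So the integral of
$\lambda$ over an orbit segment in $M\setminus L$ differs by a bounded
amount from the number of its intersections with $S$. On segments of
length $t$ this integral is therefore at least $t/T-C$. By continuity
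the same holds on $\del M_L$, and so $\lk(\mu,\kappa)\geq1/T$ on $\cp$.
\end{proof}

\section{Closed forms and almost complex structures adapted to a flow}
\label{smoothing}

We need to smooth invariant measures in such a way that the scale can be
changed without creating negative intersections. This requires two
smoothings, one for increasing and one for decreasing scale. The
following proposition is proved in the appendix.

\begin{prop}
\label{prop:smooth}
Let $\sigma\in\cm$ be a positive measure which gives mass to only
finitely many periodic orbits, and let $\eta>0$. Then there are
constants $K,\eps_*>0$ and, for each $\mu\in\cm$ with $|\mu|\leq{\rm
const}\cdot\sigma$,
\begin{itemize}
\item a continuous function $k_\mu$ on $M$,
\item two smooth families $A^\pm_\eps(\mu)$, $0<\eps\leq\eps_*$, of
1-forms on $M$, and
\item smooth closed 2-forms $\Theta^\pm(\mu)$ on $M\x(0,\eps_*]$ which
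restrict to $dA^\pm_\eps(\mu)$ on $M\x\{\eps\}$,
\end{itemize}
all linear in $\mu$, with the following properties. Let $\ck_\eps$ be
the field of convex cones of tangent vectors $Y$ with
$$
|Y-\vartheta(Y)V|\leq K\eps\,\vartheta(Y),\qquad
|A^\pm_\eps(\mu)(Y)-k_\mu\vartheta(Y)|\leq\eta\,\vartheta(Y)
$$
for both signs and all $\mu$ with $|\mu|\leq\sigma$.
\begin{enumerate}[(S1)]
\item If $|\mu|\leq\sigma$, then
$|\int k_\mu\,d\mu'-\lk(\mu',\mu)|\leq\eta$ for all $\mu'\in\cp$.
\item $\ck_\eps$ contains a neighborhood of $V$, locally uniformly in
$\eps$. If $\mu\geq0$, then $dA^\pm_\eps(\mu)$ points into $\ck_\eps$.
\item $dA^\pm_\eps(\mu)\to[\mu]$ weakly as measures when $\eps\to0$.
\item If $\mu,\mu'\geq0$, then $\Theta^\pm(\mu)\wedge\Theta^\pm(\mu')$
and $\Theta^\pm(\mu)\wedge i_V\vol$ are nonnegative multiples of $\pm
d\eps\wedge\vol$.
\end{enumerate}
\end{prop}

These forms vanish away from the support of $\sigma$. The next lemma is
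used to fill the rest of $M$.

\begin{lem}
\label{lem:background}
If $V$ is chain recurrent, there are 1-forms $\beta$ such that
$d\beta=i_Y\vol$ is nowhere zero and the angle between $Y$ and $V$ is
uniformly as small as we like.
\end{lem}

\begin{proof}
Take a closed chain through a given point, made of orbit segments of
length at least $1$ and very small jumps. Spread each jump over the
preceding unit of time. This gives a smooth closed curve through the
point whose velocity is close to $V$, and we may assume it to be
embedded. Pull back a nonnegative bump 2-form from the normal disk of a
thin tube around it. The result is closed, is nonzero along the curve,
and points in a direction close to $V$. A suitable finite sum of such
forms is nowhere zero, and it is exact because $H^2(M;\bbr)=0$.
\end{proof}

Now let $\Omega$ be a symplectic form on a 4-manifold. For 2-forms at a
point put $\langle a,b\rangle=(a\wedge b)/(\Omega\wedge\Omega)$. An
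$\Omega$-compatible complex structure $J$ at the point amounts to an
orthogonal splitting of $\Omega^\perp$ into a positive 2-plane and a
negative 3-plane. The latter consists of the primitive $(1,1)$-forms.
Writing $a=c\,\Omega+a^++a^-$ accordingly, we set
$$
|a|_J^2=c^2+\langle a^+,a^+\rangle-\langle a^-,a^-\rangle.
$$
On every $J$-complex line we have
\begin{equation}
\label{eq:line}
(c-|a^-|_J)\,\Omega\ \leq\ a\ \leq\ (c+|a^-|_J)\,\Omega.
\end{equation}
The following lemma reduces the choice of $J$ to estimates for wedge
products. Its first part is an instance of the theory of minimal vectors
\cite{RS}.

\begin{lem}
\label{lem:J}
\begin{enumerate}[(i)]
\item For $v_1,\dots,v_n\in\Omega^\perp$, the infimum over $J$ of
$\sum|v_i|_J^2$ is at most the trace norm of the matrix $(\langle
v_i,v_j\rangle)$.
\item Let $a_0,\dots,a_n$ be 2-forms with all $|\langle a_i,a_j\rangle|$
and $|\langle a_i,\Omega\rangle|$ at most $C_0$. Suppose that
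$a_0\wedge a_0=0$ and $\langle a_0,\Omega\rangle\geq1/3$. Then for each
$\eta\in(0,1)$ there is a $J$ with $|a_i|_J<C$ for all $i$ and
$|a_0-c\,\Omega|_J<c+C\eta$, where $c=\langle a_0,\Omega\rangle$ and $C$
depends only on $n$ and $C_0$. The last inequality implies that
$a_0\geq-C\eta\,\Omega$ on complex lines.
\item Suppose that finitely many strict upper bounds on the norms of
continuous 2-forms are prescribed, each on a closed subset of the
manifold and with a continuous right hand side. If they can be met at
each point, they are met by a smooth compatible $J$. One can take $J$ to
agree on a closed set with any solution given near that set.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Fix $J$ and let $SO_0(2,3)$ act on the tuple instead. Choose a tuple
of least norm in the closure of the orbit. It has the same Gram matrix.
Write it as a pair of linear maps $P^\pm$ from $\bbr^n$ to the positive
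and negative subspaces. Minimality gives $P^+(P^-)^T=0$. So the positive
semidefinite matrices $Q^\pm=(P^\pm)^TP^\pm$ satisfy $Q^+Q^-=0$, and the
Gram matrix $Q^+-Q^-$ has trace norm $\tr Q^++\tr Q^-$.

(ii) Let $v_i$ be the projection of $a_i$ to $\Omega^\perp$, so that
$\langle v_0,v_0\rangle=-c^2$. Apply (i) to
$(v_0,\sqrt\eta\,v_1,\dots,\sqrt\eta\,v_n)$. Completing the square shows
that the Gram matrix is the sum of a matrix of rank one with trace norm
$c^2+O(\eta)$ and a matrix of size $O(\eta)$. Hence
$|v_0|_J^2+\eta\sum_{i\geq1}|v_i|_J^2\leq c^2+O(\eta)$ for some $J$.
Since $|v_0|_J\geq c$, the bounds follow. Finally use (\ref{eq:line}).

(iii) The compatible complex structures at a point form a symmetric
space of nonpositive curvature. Along its geodesics $|a|_J^2$ is a sum
of exponentials with nonnegative coefficients, and so it is convex.
Local solutions can therefore be patched by taking centers of mass with
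respect to a partition of unity.
\end{proof}

\section{Holomorphic curves in a collar}
\label{curves}

Let $W=M\x[-1,1]$, with coordinate $s$ and orientation $ds\wedge\vol$,
and let $N=M\x[-s_0,s_0]$ with $0<s_0<1$. By a {\em holomorphic current}
we mean a locally finite sum of proper $J$-holomorphic subvarieties with
positive integer multiplicities. The point of the following theorem is
that its constants do not depend on the geometry inside $N$.

\begin{thm}
\label{thm:curves}
Let $\Omega_0$ be a symplectic form on $W$ and $J_0$ a compatible almost
complex structure. Let $h$ be a smooth positive $(1,1)$-form on
$W\setminus\iNt N$, not necessarily closed, and let $\delta>0$. Then
there are $R,R'>0$ with the following property. For every symplectic
form $\Omega$ and compatible $J$ which agree with $\Omega_0$ and $J_0$
outside $N$, there is a holomorphic current $\Sigma$ in $\iNt W$ with
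$\int_\Sigma\Omega\leq R'$ and
\begin{equation}
\label{eq:area}
\frac1R\left(\int_\Sigma\Omega-\int_{\Sigma\setminus N}h\right)\leq
\frac12\left(\int_W\Omega^2-\int_{W\setminus N}h^2\right)+\delta.
\end{equation}
\end{thm}

Note that $\int_W\Omega^2=\int_W\Omega_0^2$ by Stokes' theorem. We begin
by closing up $W$.

\begin{lem}
\label{lem:closure}
For every sufficiently large $E$ there are a closed, connected, oriented
Riemannian 4-manifold $X\supset W$ and a closed self-dual 2-form on $X$
which extends $\Omega_0$ and vanishes transversally. The group
$H^2(X;\bbz)/{\rm torsion}$ is generated by a class $H$ with $H^2=1$,
and the form represents $\sqrt E\,H$.
\end{lem}

\begin{proof}
Embed $W$ in $Q=M\x S^1$, and extend a primitive of $\Omega_0$ to a
1-form $\alpha_0$ on $Q$. Then $d\alpha_0$ is symplectic on a slightly
larger collar $W'$. Choose a metric on $Q$ for which it is self-dual on
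$W'$. Since $b_2(Q)=0$, the operator $d^-$ from 1-forms to
anti-self-dual 2-forms has the right inverse $P=d^*(d^-d^*)^{-1}$. Its
kernel is smooth off the diagonal.

Consider a point source $w\delta_p$ with $0\neq w\in\Lambda^-_p$. In
normal coordinates $z$ at $p$ we have
$P(w\delta_p)=\alpha_w+O(|z|^{-2})$, with the corresponding estimates
for derivatives. Here $\alpha_w$ is the Euclidean solution, which is
homogeneous of degree $-3$. Let $y$ be the coordinate obtained from $z$
by an inversion followed by a reflection. In this coordinate $d\alpha_w$
is closed and self-dual. Its coefficients are harmonic and homogeneous
of degree $0$, hence constant. They are not all zero. Otherwise the
distribution $d\alpha_w$ would be a constant 2-form times $\delta_p$,
which is closed only if it vanishes, whereas $d^-\alpha_w=w\delta_p$. So
$d\alpha_w$ is a constant symplectic form in the coordinate $y$. It also
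follows that there is an $r_1>0$ such that
\begin{equation}
\label{eq:span}
w\mapsto dP(w\delta_p)(x)\quad\text{maps onto }\Lambda^+_x
\quad\text{if }0<{\rm dist}(x,p)<r_1.
\end{equation}

Choose a collar $W''$ with $W\subset\iNt W''$ and $W''\subset\iNt W'$,
so large that $W'\setminus W''$ lies within distance $r_1/2$ of $\del
W'$. Approximate $d^-\alpha_0$ weakly by a Riemann sum
$\sum_{j=1}^nw_j\delta_{p_j}$, where the $p_j$ are $r_1/2$-dense in
$Q\setminus\iNt W'$, and put
$$
\alpha=\alpha_0-P\Big(d^-\alpha_0-\sum w_j\delta_{p_j}\Big).
$$
Then $d\alpha$ is self-dual away from the $p_j$, and $\alpha$ is as
$C^1$-close to $\alpha_0$ on $W''$ as we wish. By (\ref{eq:span}) and
Sard's theorem, a small change of the $w_j$ makes them all nonzero and
makes $d\alpha$ transverse to the zero section of $\Lambda^+$. Using a
cutoff in $W''$, we arrange that $\alpha=\alpha_0$ on $W$, while
$d\alpha$ stays symplectic on $W''$.

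In the coordinate $y$ at $p_j$, the form $\alpha-\alpha_{w_j}$ is
bounded and its differential is $O(1/|y|)$. We cut it off in the region
$\varrho\leq|y|\leq2\varrho$ with $\varrho$ large. The form $d\alpha$
stays symplectic there and becomes constant for $|y|\geq2\varrho$.
Remove the sets $\{|y|>3\varrho\}$, and attach the complement of $n$
disjoint Darboux balls of the appropriate sizes in $\bbc P^2$, scaled so
that lines have area $\sqrt E$. For large $E$ such balls exist in the
complement of a line. The result is
$$
X\cong Q\,\#\,\bbc P^2\,\#\,(n-1)(S^1\x S^3),
$$
which has the stated cohomology. We keep the metric near the zeros, and
extend it so that the form is self-dual everywhere.
\end{proof}

We use two results from Seiberg--Witten theory. Let $X$ be a closed
oriented Riemannian 4-manifold with $b^+=1$. Let $\Omega$ be a closed
self-dual form which vanishes transversally along $Z$. It determines an
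almost complex structure on $X\setminus Z$, with canonical bundle $K_X$.
Fix a Spin$^c$ structure with determinant line $\mathcal L$.

\medskip\noindent
{\bf Taubes' theorem} \cite[Theorem~2.2]{Ta}. {\em Suppose that the
Seiberg--Witten equations with perturbation $-ir\Omega/4$ have solutions
for a sequence $r\to\infty$. Then there is a holomorphic current
$\Sigma$ in $X\setminus Z$ whose support has finite $\Omega$-area, such
that $2[\Sigma]\in H_2(X,Z)$ is Poincar\'e dual to $c_1(\mathcal
L\otimes K_X)$. Along a subsequence, the zero sets of the principal
components of the spinors converge to the support of $\Sigma$ in the
Hausdorff distance. Moreover, $c_1(\mathcal L)\cdot[\Omega]$ is bounded
below in terms of $\Omega$ and the metric.}

\medskip\noindent
The principal component is the one denoted by $\alpha$ in \cite{Ta}. It
is a section of a complex line bundle over $X\setminus Z$.

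\medskip\noindent
{\bf Wall crossing} \cite{OT}. {\em Suppose that the moduli space has
expected dimension $2k+b_1(X)$ with $k\geq0$. Evaluate on it the product
of the $k$-th power of the point class with the classes of a basis of
$H_1(X;\bbz)/{\rm torsion}$. The resulting invariants in the two
chambers differ by $\pm1$.}

\begin{lem}
\label{lem:points}
Let $X$ be as in Lemma~\ref{lem:closure}, with a metric inducing $J_0$
on $W$. There are constants $q_0$ and $c_0$ such that the following
holds for every modification $(\Omega,J)$ inside $N$ and every integer
$q\geq q_0$. Through any $q(q+1)/2-1$ points of $X\setminus Z$ there
passes a holomorphic current $\Sigma$ with $\int_\Sigma\Omega=q\sqrt
E+c_0$.
\end{lem}

\begin{proof}
Since $H^2(N,\del N;\bbr)=0$, the modification changes neither
$[\Omega]$ nor the real class $c_1(K_X)$. Take $c_1(\mathcal
L)=(2q+1)H$ modulo torsion. The Dirac operator has complex index
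$q(q+1)/2$, so that $k=q(q+1)/2-1$. The last assertion of Taubes'
theorem, applied to $-\Omega_0$, shows that for large $q$ the invariant
vanishes in the chamber of $-[\Omega]$. Hence it is nonzero in the
chamber of $[\Omega]$.

The value of the principal component at a point of $X\setminus Z$ is a
section of a line bundle over the moduli space whose Euler class is the
point class. So for all large $r$ there is a solution whose principal
component vanishes at the $k$ given points. Taubes' theorem provides
$\Sigma$ through these points.

It remains to compute the area. Let $\rho$ be the distance to $Z$. Near
$Z$ we have $\Omega=d\beta$ with $|\beta|\leq C\rho^2$, and
$|\Omega|\geq\rho/C$. For small $t$ the forms
$\Omega_t=\Omega-d(\psi(\rho/t)\beta)$ have compact support in
$X\setminus Z$ and satisfy $|\Omega_t|\leq C|\Omega|$. Their class in
$H^2_c(X\setminus Z;\bbr)$ depends neither on $t$ nor on the
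modification. By dominated convergence, the area of each component of
$\Sigma$ equals the integral of $\Omega_t$ over it. In particular each
component meets a fixed compact subset of $X\setminus Z$, so there are
only finitely many. Thus
$$
2\int_\Sigma\Omega=c_1(\mathcal L)\cdot[\Omega]+c_1(K_X)\cdot[\Omega_t],
$$
which is the required formula.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Put $\Delta=\int_W\Omega^2-\int_{W\setminus N}h^2$, and choose $E$ so
large that
\begin{equation}
\label{eq:E}
E-\sqrt{E(E-\Delta)}<\tfrac12\Delta+\tfrac12\delta.
\end{equation}
Extend $h$ by $\Omega$ outside $W$, so that $\int_{X\setminus
N}h^2=E-\Delta$. The form $h$ defines a Hermitian metric on
$X\setminus(N\cup Z\cup\del W)$. For holomorphic currents the
monotonicity formula says that $e^{Cr}r^{-2}$ times the $h$-area in a
ball of radius $r$ is nondecreasing, where $C$ is locally uniform.

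Let $\epsilon>0$. By Vitali's theorem there are finitely many disjoint
small balls $B_i$ for this metric, of radii $r_i$, such that the numbers
$a_i=\pi r_i^2$ satisfy $\sum a_i^2\geq E-\Delta-\epsilon$. We take them
so small that $e^{Cr_i}(1-\epsilon)\leq1-\epsilon/2$.

We claim that for each $m\geq1$ there are $m(m+1)/2$ points in $B_i$
such that every holomorphic current through them has $h$-area at least
$(1-\epsilon)ma_i$ in $B_i$. Choose a set $F\subset\bbc^2$ of $m(m+1)/2$
points which lies on no algebraic curve of degree less than $m$. Place
copies $tF$ at the center of $B_i$ and let $t\to0$. If the claim failed
for all of them, monotonicity would bound the area of the offending
currents by $(1-\epsilon/2)m\pi r^2$ in every concentric ball of radius
$r$. After rescaling by $1/t$, a subsequence would converge to a closed
positive integral $(1,1)$-current in $\bbc^2$ with the same bound. By
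monotonicity its support contains $F$. By the theorems of King \cite{Ki}
and Stoll \cite{St} it is an algebraic curve of degree less than $m$.
This contradiction proves the claim.

Now take $m_i=\lfloor(1-\epsilon)\,q\,a_i(\sum a_j^2)^{-1/2}\rfloor$.
For large $q$ we have $\sum m_i(m_i+1)/2\leq q(q+1)/2-1$. So
Lemma~\ref{lem:points} gives a current $\Sigma$ through all the
corresponding points, and
$$
\int_\Sigma\Omega-\int_{\Sigma\setminus N}h\leq
q\Big(\sqrt E-(1-\epsilon)^2\sqrt{E-\Delta-\epsilon}\Big)+c_0+\sum a_i.
$$
The part of $\Sigma$ outside $W$ contributes zero to the left hand side.
Set $R=q/\sqrt E$ and $R'=q\sqrt E+c_0$. Choosing first $\epsilon$ small
and then $q$ large, we obtain (\ref{eq:area}) from (\ref{eq:E}). None of
these choices depends on the modification inside $N$.
\end{proof}

\section{Birkhoff sections for flows}
\label{sections}

We can now prove the results stated in the introduction.

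\subsubsection*{Proof of Theorem~\ref{thm:periodic}}

Suppose that $\lk(\gamma,\nu)\leq0$ for all periodic orbits $\gamma$.
There is no unlinked measure, so Lemma~\ref{lem:convex}(ii) gives
$\kappa\in\cm$ with $\lk(\cdot,\kappa)\geq3$ on $\cp$. Adding a large
multiple of the given probability measure to $2(|\nu|+|\kappa|)$, we
obtain $\sigma\in\cm$ with
$$
\sigma\geq2(|\nu|+|\kappa|),\qquad \ell:=\lk(\sigma,\nu)>0.
$$
In this proof, $C$ and the constants in $O(\cdot)$ depend only on the
data chosen so far. We fix $\delta>0$, small in terms of these data, and
put $\eta=\delta^2$.

\medskip\noindent
{\em Step 1: Smoothing.} Remove from $\sigma$, $\nu$ and $\kappa$ the
mass on all but finitely many periodic orbits, in such a way that
$\sigma$ loses mass at most $\eta$. This preserves the inequality
between the measures and changes their linking numbers with probability
measures by $O(\eta)$. Apply Proposition~\ref{prop:smooth} to the
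truncated $\sigma$. Whenever a measure appears as an argument of $k$,
$A$ or $\Theta$, we mean the truncated one.

By (S1) and Lemma~\ref{lem:convex}(i), there are smooth functions
$f_\kappa$ and $f_\nu$ such that
$$
b:=k_\kappa+df_\kappa(V),\qquad k:=k_\nu+df_\nu(V)
$$
satisfy $2\leq b\leq C$ and $|k|\leq C$. We have
\begin{equation}
\label{eq:k}
\Big|\int k\,d\mu-\lk(\mu,\nu)\Big|\leq C\eta\|\mu\|
\qquad\text{for all }\mu\in\cm.
\end{equation}
Fix $\eps_0\leq\eps_*$ with $K\eps_0(1+|df_\kappa|+|df_\nu|)\leq\eta$.
By (S1)--(S3) we can also require that
\begin{equation}
\label{eq:helicity}
\int_MA^\pm_{\eps_0}(\mu)\wedge dA^\pm_{\eps_0}(\mu')=\lk(\mu,\mu')+O(\eta)
\qquad\text{for }\mu,\mu'\in\{\sigma,\nu,\kappa\}.
\end{equation}
Let $0<\eps_1<\eps_0$. At the end we will let $\eps_1\to0$, with
$\delta$ and $\eps_0$ fixed.

\medskip\noindent
{\em Step 2: The symplectic form.} Put $N=M\x[-3\delta,3\delta]$. All
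interpolating functions of $s$ in this step are smooth and monotone, and
they are constant near the ends of their intervals. Let $\eps(s)$ equal
$\eps_0$ for $|s|\geq2\delta$ and $\eps_1$ for $|s|\leq\delta$. We
define 1-forms $A_s(\mu)$ on $M$ and closed 2-forms $\Theta(\mu)$ on $W$
as follows.
\begin{itemize}
\item For $\pm s\geq\delta$, let $A_s=A^\pm_{\eps(s)}$, and let $\Theta$
be the pullback of $\Theta^\pm$ under $s\mapsto\eps(s)$.
\item For $|s|\leq\delta$, let $A_s$ run through convex combinations
from $A^-_{\eps_1}$ to $A^+_{\eps_1}$ at speed $O(1/\delta)$, and let
$\Theta=ds\wedge\del_sA_s+dA_s$.
\end{itemize}
Here and below, $dA_s$ denotes the differential on $M$. Put
$$
\lambda_s=A_s(\kappa)+df_\kappa,\qquad a_s=A_s(\nu)+df_\nu.
$$
For $Y\in\ck_{\eps(s)}$ we then have
\begin{equation}
\label{eq:cone}
|\lambda_s(Y)-b\,\vartheta(Y)|\leq2\eta\,\vartheta(Y),\qquad
|a_s(Y)-k\,\vartheta(Y)|\leq2\eta\,\vartheta(Y).
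\end{equation}

By Lemma~\ref{lem:background} and (S2), choose $\beta_0$, independent of
$\eps_1$, with $d\beta_0$ nowhere zero and pointing into $\ck_{\eps_0}$.
Choose $\beta_1$ with $d\beta_1$ nowhere zero and pointing into
$\ck_\eps$ for all $\eps\in[\eps_1,\eps_0]$. We will shortly require its
direction to be still closer to $V$. Scale both forms so that
$|\beta_i|+|d\beta_i|\leq\eta$. Let $\beta(s)$ equal $\beta_0$ for
$|s|\geq3\delta$ and $\beta_1$ for $|s|\leq2\delta$, and run through
convex combinations at speed $O(1/\delta)$ in between. Let $\Theta_0$ be
the differential of $\beta(s)$ on $W$, and define
$$
\Lambda=ds\wedge\lambda_s,\qquad
\Pi=\Theta(\sigma)+s\,\Theta(\kappa)+\Theta_0,\qquad
\Omega=\Lambda+\Pi.
$$
Since $d\Pi=ds\wedge d\lambda_s=-d\Lambda$, the form $\Omega$ is closed.
On a neighborhood of $W\setminus\iNt N$ it does not depend on $\eps_1$.

Consider the positive volume form
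$$
v=ds\wedge\vartheta\wedge\big(dA_s(\sigma)+d\beta(s)\big).
$$
Let $\Theta'$ and $\Theta''$ be any two of the forms $\Theta_0$ and
$\Theta(\mu)$ with $0\leq\mu\leq2\sigma$. Their restrictions to
$M\x\{s\}$ point into $\ck_{\eps(s)}$, and $0\leq
ds\wedge\vartheta\wedge\Theta'\leq2v$. We claim that
\begin{equation}
\label{eq:products}
\Theta'\wedge\Theta''\geq-C\delta\,v\ \text{ on }W,\qquad
|\Theta'\wedge\Theta''|\leq C\delta\,v\ \text{ for }|s|\leq\delta.
\end{equation}
For $|s|\geq3\delta$ the product vanishes. For $2\delta\leq|s|\leq3\delta$
the claim follows from $|\del_s\beta|\leq C\eta/\delta$. For
$\delta\leq|s|\leq2\delta$ it follows from (S4), once the direction of
$d\beta_1$ is close enough to $V$. For $|s|\leq\delta$ it follows from
the bound $|\del_sA_s(\mu)(Y)|\leq C(\eta/\delta)\,\vartheta(Y)$ on
$\ck_{\eps_1}$.

By (\ref{eq:cone}) we have $\Lambda\wedge\Theta'\geq0$. Since
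$\sigma+s\kappa\geq\sigma/2$, we also have $\Lambda\wedge\Pi\geq v/2$.
For small $\delta$ this gives
$$
\Omega^2=2\Lambda\wedge\Pi+\Pi^2\geq v/2.
$$
So $\Omega$ is symplectic. For $|s|\leq\delta$ we get in addition
$\langle\Lambda,\Omega\rangle\geq1/3$. Finally, Stokes' theorem and
(\ref{eq:helicity}) give
\begin{equation}
\label{eq:volume}
\int_N\Omega^2=\lk(\sigma+3\delta\kappa,\sigma+3\delta\kappa)
-\lk(\sigma-3\delta\kappa,\sigma-3\delta\kappa)+O(\eta)=O(\delta).
\end{equation}

\medskip\noindent
{\em Step 3: The almost complex structure.} At a point of level $s$, the
form $\Omega$ is the sum of
$$
\Lambda,\quad\Theta_0,\quad\Theta(\nu_+),\quad\Theta(\nu_-),\quad
\Theta(\sigma+s\kappa-|\nu|),
$$
where $\nu=\nu_+-\nu_-$ is the Jordan decomposition. All pairwise
products of these five forms are at least $-C\delta\,\Omega^2$, and they
add up to $\Omega^2$. So they are all bounded by $C\Omega^2$ in absolute
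value. In particular $\langle\Theta(\nu),\Theta(\nu)\rangle$ and
$\langle\Theta(\nu),\Omega\rangle$ are bounded.

Next, let $\zeta$ be a covector on $M$ with $|\zeta(Y)|\leq
C\vartheta(Y)$ on $\ck_{\eps(s)}$. Then $ds\wedge\zeta$ has bounded
pairing with $\Omega$ and with $\Theta(\nu)$, and any two forms of this
type have pairing zero. This applies to $\lambda_s$ and $a_s$. Choose
1-forms $\zeta_1,\zeta_2,\zeta_3$ of norm at most $1$ which span the
annihilator of $V$ at each point. For $|s|\leq\delta$ it also applies to
\begin{equation}
\label{eq:tests}
\vartheta,\qquad\frac{\lambda_s-b\,\vartheta}{\eta},\qquad
\frac{a_s-k\,\vartheta}{\eta},\qquad\frac{\zeta_i}{K\eps_1}.
\end{equation}
Lemma~\ref{lem:J} therefore provides a compatible $J$, independent of
$\eps_1$ outside $N$, with the following properties.
\begin{enumerate}[(J1)]
\item $|\Theta(\nu)|_J\leq C$ and $|ds\wedge a_s|_J\leq C$ on $W$.
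\item For $|s|\leq\delta$ we have $|ds\wedge\zeta|_J\leq C$ for all
$\zeta$ in (\ref{eq:tests}), and $\Lambda\geq-C\eta\,\Omega$ on complex
lines.
\end{enumerate}

\medskip\noindent
{\em Step 4: The curve.} On $B=M\x[-1,-3\delta)$ the form $a_s$ depends
neither on $s$ nor on $\eps_1$. Fix a function $\chi(s)$ which vanishes
near $-1$ and equals $1$ for $s\geq-1/2$. Define a closed 2-form $\Xi$
on $W$ by $\Xi=d(\chi a_s)$ on $B$ and $\Xi=\Theta(\nu)$ for
$s\geq-1/2$. By (J1) we have $|\Xi|_J\leq C$, and by (\ref{eq:helicity})
$$
\int_B\Xi\wedge\Omega=\int_{M\x\{-3\delta\}}a_s\wedge\Omega=\ell+O(\delta).
$$
Apply Theorem~\ref{thm:curves} with $h=\Omega+\sqrt\delta\,\Xi^{1,1}$ on
$B$ and $h=\Omega$ for $s\geq3\delta$. This form is positive for small
$\delta$. We obtain constants $R,R'$ independent of $\eps_1$, and a
current $\Sigma$ for each $\eps_1$. Put
$$
S=\frac1R\int_{\Sigma\cap N}\Omega,
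$$
so that $0\leq S\leq R'/R$. By (\ref{eq:area}) and (\ref{eq:volume}),
$$
S-\frac{\sqrt\delta}R\int_{\Sigma\cap B}\Xi\ \leq\
-\sqrt\delta\,\ell+C\delta.
$$

For almost every $s\in(-\delta,\delta)$ the slice $F_s$ of $\Sigma$ at
level $s$ is an integral 1-cycle in $M$. We orient it as the boundary of
the part of $\Sigma$ below this level. The form $\Xi$ has a primitive
which vanishes near $s=-1$, and on the level $s$ this primitive differs
from $a_s$ by an exact form. So for small $\delta$, Stokes' theorem and
(\ref{eq:line}) give
\begin{equation}
\label{eq:lower}
\int_{F_s}a_s\ \geq\ \int_{\Sigma\cap B}\Xi-CRS\ \geq\
\frac R2\Big(\ell+\frac S{\sqrt\delta}\Big).
\end{equation}

\medskip\noindent
{\em Step 5: The limit.} By the coarea formula, the integral of
$\int_{F_s}|\zeta|$ over an interval of levels equals the integral of
$|ds\wedge\zeta|$ over the corresponding part of $\Sigma$. The same
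holds for negative parts, which we denote by a subscript $-$. By (J2)
there is thus an $s\in(-\delta,\delta)$ such that $F=F_s$ satisfies
(\ref{eq:lower}) and, with $T=CRS/\delta$,
$$
\int_F|\vartheta|\leq T,\qquad\int_F|\zeta_i|\leq K\eps_1T,
$$
$$
\int_F|a_s-k\,\vartheta|+\int_F|\lambda_s-b\,\vartheta|
+\int_F(\lambda_s)_-\leq\eta T.
$$
Since $b\geq1$, the last line implies $\int_F\vartheta_-\leq\eta T$.

Now let $\eps_1\to0$. Along a subsequence $S$ and $T$ converge, and we
keep the same letters for their limits. The cycles $F$ have bounded
mass. By the compactness theorem for integral currents \cite{Fe}, we may
assume that they converge to an integral cycle $F_\infty$ of mass at
most $T$. It vanishes on all multiples of the $\zeta_i$ by functions, so
it is tangent to $V$. In a flow box it is therefore a finite integral
combination of flow lines. Hence $F_\infty=\sum n_i\gamma_i$ for
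finitely many distinct periodic orbits $\gamma_i$ and integers $n_i$.

For continuous $0\leq\phi\leq1$ we have
$F_\infty(\phi\,\vartheta)\geq-\eta T$. So the terms with $n_i<0$ have
total mass at most $\eta T$. The other terms have nonpositive linking
number with $\nu$ by assumption. Hence $\lk(F_\infty,\nu)\leq C\eta T$.
Together with (\ref{eq:lower}) and (\ref{eq:k}) this gives
$$
\frac R2\Big(\ell+\frac S{\sqrt\delta}\Big)\ \leq\
F_\infty(k\,\vartheta)+\eta T\ \leq\ C\eta T\ \leq\ C\delta RS.
$$
Since $\ell>0$ and $C$ does not depend on $\delta$, this is impossible
for small $\delta$. \hfill$\Box$

\subsubsection*{Proof of Theorem~\ref{thm:main}}

If there is a Birkhoff section, then Proposition~\ref{prop:fried} shows
that no measure is unlinked. Conversely, suppose that there is no
unlinked measure, and let $\mu\in\cp$. Then $\lk(\mu',\mu)\neq0$ for
some $\mu'\in\cp$. Theorem~\ref{thm:periodic}, applied to $\nu=\mu$ or
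to $\nu=-\mu$, gives a periodic orbit $\gamma$ with
$\lk(\mu,\gamma)\neq0$. So the functions $\lk(\cdot,\gamma)$ have no
common zero on $\cp$. By Lemma~\ref{lem:convex}(ii) a finite combination
of them is positive, and Proposition~\ref{prop:fried} provides the
section. \hfill$\Box$

\subsubsection*{Proofs of Corollaries~\ref{cor:geodesible} and
\ref{cor:contact}}

Suppose that $i_Vd\lambda=0$. Then $d\lambda=[\kappa]$ for a signed
invariant measure $\kappa$ with smooth density. The form
$G_{[\kappa]}-\lambda$ is exact, so that
\begin{equation}
\label{eq:action}
\lk(\mu,\kappa)=\int\lambda(V)\,d\mu\qquad\text{for all }\mu\in\cm.
\end{equation}
If $\lambda(V)>0$, it follows that no measure is unlinked. This proves
Corollary~\ref{cor:geodesible}, and with it the necessity of the
conditions in Corollary~\ref{cor:contact}.

For their sufficiency, orient $M$ by $\upsilon$ and take $\kappa$ as in
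Proposition~\ref{prop:fried}. By (\ref{eq:action}) we have
$\lk(\mu,\upsilon)=\int\alpha(V)\,d\mu$. So for small $t>0$ the measure
$\nu=t\kappa-\upsilon$ has nonpositive linking number with all periodic
orbits. Theorem~\ref{thm:periodic} then gives $\int\alpha(V)\,d\mu\geq
t\lk(\mu,\kappa)>0$ for all $\mu\in\cp$. By Lemma~\ref{lem:convex}(i),
some form $\alpha+df$ is positive on $V$. \hfill$\Box$

\section*{Appendix: Proof of Proposition~\ref{prop:smooth}}

We define the objects for diffuse measures and for each of the finitely
many periodic orbits carrying mass, and extend them linearly.

\medskip\noindent
{\em Diffuse measures.} We replace each orbit by a bundle of satellites
which twist around it faster than the flow does. Let $\xi=V^\perp$, with
a metric connection, and let $j$ be the positive rotation of $\xi$ by a
right angle. For $n\in\bbr$ let $V_n$ be the vector field on the total
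space of $\xi$ given at $(x,z)$ by the horizontal lift of $V$ plus the
vertical vector $n\,jz$. Multiply $\mu$ by a fixed smooth rotation
invariant probability density supported in the unit disks of $\xi$. The
product is invariant under $V_n$, and so it defines a closed 1-current
$\tilde\mu$ in $\xi$.

Let $\omega_\eps$ be the image of $\tilde\mu$ under
$(x,z)\mapsto\exp_x(\eps z)$. Let $\Theta$ be the image of the product
current $(0,\eps_*]\x\tilde\mu$ under
$(\eps,x,z)\mapsto(\eps,\exp_x(\eps z))$. If $x$ is restricted to one
flow line of a flow box, these maps are local diffeomorphisms. Hence
both images are smooth closed 2-forms, and $\Theta$ restricts to
$\omega_\eps$. For a large $n_0$ to be chosen shortly, we take $n=\pm
n_0$ and set
$$
A^\pm_\eps(\mu)=G_{\omega_\eps},\qquad\Theta^\pm(\mu)=\Theta,\qquad
k_\mu=g_\mu.
$$
Properties (S1) and (S3) are immediate.

To describe the forms at a point $y$, consider the small vectors $u\in
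T_yM$ for which $x=\exp_yu$ satisfies $\exp_x^{-1}y\in\xi_x$. They form
a surface which is tangent to $\xi_y$ at $0$. Let $Y(u)\in T_yM$ be the
image under $d\exp$ of $V_n$ at $(x,\exp_x^{-1}y)$. Then $Y=Y_0+nY_1$,
where $Y_0$ and $Y_1$ are smooth and independent of $n$ and $\eps$, with
$$
Y_0(0)=V(y),\qquad Y_1(0)=0,\qquad dY_1(0)=-j.
$$
Let $\mu\geq0$. The form $\omega_\eps$ at $y$ and the form $\Theta$ at
$(\eps,y)$ are dual, by means of $\vol$ and $d\eps\wedge\vol$, to
$$
\int Y(u)\,dP(u)\quad\text{and}\quad\int b(u)\,dP(u),\qquad
\text{where }b(u)=(\del_\eps-u/\eps)\wedge Y(u).
$$
Here $P$ is a positive measure on $\{|u|\leq\eps\}$, whose mass
$\rho(y)$ is at most $C\eps^{-3}\mu(B(y,2\eps))$. The form $i_V\vol$ is
dual to $b(0)$. Now
\begin{align*}
(d\eps\wedge\vol)\big(b(u)\wedge b(u')\big)
&=\eps^{-1}\vol\big(Y(u),\,u-u',\,Y(u')-Y(u)\big)\\
&=\eps^{-1}|u-u'|^2\big(n+O(1+n^2\eps)\big).
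\end{align*}
Choose $n_0$ large and then $\eps_*$ small. Then this expression is zero
or has the sign of $n$, which proves (S4) for diffuse measures.

We claim next that, uniformly on $M$ and for diffuse $\mu$ with
$|\mu|\leq\sigma$,
\begin{equation}
\label{eq:diffuse}
\eps\,|A^\pm_\eps(\mu)|\to0\quad\text{and}\quad
A^\pm_\eps(\mu)(V)\to g_\mu\qquad\text{as }\eps\to0.
\end{equation}
We may assume $\mu\geq0$. Let $m(r)$ be the function $m_{\sigma'}(r)$ of
\S~\ref{linking} for the diffuse part $\sigma'$ of $\sigma$. The bound
on $\rho$ and a dyadic decomposition give
$$
\eps\int\frac{\rho(y)}{{\rm dist}(x,y)^2}\vol(y)\leq
C\eps\int\frac{d\mu(y)}{(\eps+{\rm dist}(x,y))^2}\leq
C\sum_{i\geq0}2^{-i}m(2^i\eps),
$$
which tends to $0$. By (\ref{eq:kernel}) this proves the first
assertion. Since $Y(u)=V+O(\eps)$, it also shows that
$$
A^\pm_\eps(\mu)(V)(x)=\int g(x,y)\rho(y)\vol(y)+o(1).
$$
In a flow box, $\rho(t,w)$ is at most $C\eps^{-2}$ times the transverse
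measure of the disk of radius $C\eps$ about $w$, and this bound does not
depend on $t$. As in (\ref{eq:near}), the ball $B(x,r)$ therefore
contributes at most $Cm(r)$ to the last integral if $\eps\leq r$. Away
from the diagonal $g$ is uniformly continuous, and $\rho\vol$ arises
from $\mu$ by moving mass a distance of at most $\eps$. This proves
(\ref{eq:diffuse}).

\medskip\noindent
{\em Periodic orbits.} Apply Lemma~\ref{lem:angle} to each $\gamma$,
with disjoint tubes and with a number $\eta'$ that is small in terms of
$\eta$ and $\sigma$. This defines $k_\gamma$ and gives (S1). Put
$\varpi_\pm=\varpi\mp2\eta'\,dt$. For a large $K_1$ to be chosen, let
$$
A^\pm_\eps(\gamma)=\lambda_\gamma-\psi\Big(\frac r{K_1\eps}\Big)\varpi_\pm.
$$
This form is smooth on $M$. Let $\Theta^\pm(\gamma)$ be its differential
on $M\x(0,\eps_*]$. Then
$$
\Theta^\pm(\gamma)=\phi\cdot\Big(\frac{dr}r-\frac{d\eps}\eps\Big)
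\wedge\varpi_\pm,
$$
where $\phi\geq0$ is supported in $\{K_1\eps\leq r\leq2K_1\eps\}$. So
$dA^\pm_\eps(\gamma)$ is a Thom form for $\gamma$. It points along the
vector $Y_\pm$ determined by $dt(Y_\pm)=1$ and
$dr(Y_\pm)=\varpi_\pm(Y_\pm)=0$, and $Y_\pm=V+O(r)$. This gives (S3).

The wedge product of any two of the forms $\Theta^\pm(\gamma)$ with the
same sign is zero. For $K_1\eps\leq r\leq2r_0$ the forms $dr/r$,
$\varpi$ and $\varpi_\pm$ have norm $O(1/(K_1\eps))$, while $dr(V)/r$ is
bounded. For $|u|\leq\eps$ it follows that
$$
\varpi(Y(u))=\varpi(V)+O(1/K_1),
$$
$$
\Theta^\pm(\gamma)\big(b(u)\big)=\frac\phi\eps
\Big(\pm2\eta'\,dt(V)-\varpi(V)+O(1/K_1)\Big),
$$
with constants independent of $K_1$. Choose $K_1$ large and then
$\eps_*$ small. Then the last bracket has the sign $\pm$, which
completes the proof of (S4).

\medskip\noindent
{\em The cone.} It remains to prove (S2). Let $Y$ be one of the vectors
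$Y(u)$ with $|u|\leq\eps$ and $n=\pm n_0$, or one of the vectors $Y_\pm$
at a point with $K_1\eps\leq r\leq2K_1\eps$. These include $V$. For a
suitable $K$ they all satisfy $|Y-\vartheta(Y)V|\leq\frac12K\eps\,
\vartheta(Y)$. For diffuse $\mu$ with $|\mu|\leq\sigma$, it follows from
(\ref{eq:diffuse}) that $A^\pm_\eps(\mu)(Y)-k_\mu\vartheta(Y)\to0$
uniformly.

For a periodic orbit we write
$$
A^\pm_\eps(\gamma)=\Big(\lambda_\gamma-\psi\big(\tfrac r{r_0}\big)\varpi\Big)
+\Big(\psi\big(\tfrac r{r_0}\big)-\psi\big(\tfrac r{K_1\eps}\big)\Big)\varpi
\pm2\eta'\psi\big(\tfrac r{K_1\eps}\big)dt.
$$
The first term is a fixed smooth form whose value on $V$ is $k_\gamma$.
The second is supported in $\{K_1\eps\leq r\leq2r_0\}$, where
$|\varpi(Y)|\leq2\eta'$ for all our vectors $Y$ if $K_1$ is large. Hence
$|A^\pm_\eps(\gamma)(Y)-k_\gamma\vartheta(Y)|\leq5\eta'\vartheta(Y)$ for
small $\eps$.

If $\eta'$ and $\eps_*$ are small enough, all these vectors therefore
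satisfy the inequalities defining $\ck_\eps$ with $K/2$ and $\eta/2$ in
place of $K$ and $\eta$. The cone is convex, and the forms
$A^\pm_\eps(\mu)$ with $|\mu|\leq\sigma$ are bounded locally uniformly
in $\eps$. This proves (S2). \hfill$\Box$

\end{document}
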